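\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mmse}{\operatorname{mmse}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\numberwithin{equation}{section}

\title{Spiked Tensors at the Generic Rank:\\ Mutual Information, Bayes Risk, and Phase Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A tensor of order $p\ge3$ and side $n$ has room for on the order of $n^{p-1}$ rank-one components. Exact statistical theory for noisy tensors has treated far smaller ranks. This paper solves the spiked tensor model with rank proportional to $n^{p-1}$, for arbitrary centered i.i.d.\ factors and at every signal-to-noise ratio. The limiting mutual information and Bayes risk are given by an explicit finite-dimensional formula. In that formula, each component faces a rank-one problem in which the others act as additional white Gaussian noise.

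The formula has a discontinuous phase transition. Below it, multiplying the data by a scalar is Bayes optimal, and the factors cannot be estimated. Above it, the risk drops and the factors can be estimated, given vanishing side information to label them. For Gaussian factors of equal length, the threshold is finite exactly when the rank is below the generic rank $n^{p-1}/p$ to leading order.
\end{abstract}

\section{Introduction}

In the spiked tensor model, the data $Y\in\R^{n_1\times\cdots\times n_p}$ are a noisy sum of $r$ rank-one components:
\begin{equation}\label{model}
Y=\sqrt{\lambda n}\,T+Z,\qquad T=\sum_{a=1}^rT_a,\qquad T_a=x_a^1\otimes\cdots\otimes x_a^p .
\end{equation}
Here $n=n_1$, the factors $x_a^l\in\R^{n_l}$ are random vectors of norm close to one, and $Z$ is white Gaussian noise. Put $m=n_2\cdots n_p$, $u_a=x_a^1$, and $v_a=x_a^2\otimes\cdots\otimes x_a^p$. Unfolding $Y$ gives an $n\times m$ signal-plus-noise matrix with vanishing aspect ratio $\beta_n=n/m$:
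\[
\frac1{\sqrt m}Y=\sum_{a=1}^r\theta\,u_av_a^\top+\frac1{\sqrt m}Z,\qquad\theta=(\lambda\beta_n)^{1/2}.
\]

\subsection{Fixed-rank asymptotic}

For fixed $r$, two scales of signal strength are understood.

{\it Spectral estimation.} Feldman \cite{F} shows that the left singular vectors of a long matrix begin to correlate with the signal at $\theta=\beta_n^{1/4}$, and that the right singular vectors remain uninformative on this scale. This locates the threshold of the unfolding method of Montanari and Richard \cite{MR}; see also \cite{BHH,FD}.

{\it Optimal estimation.} An estimator that uses the product structure of $v_a$ succeeds on the much smaller scale $\theta\asymp\beta_n^{1/2}$, that is, at constant $\lambda$ \cite{LML,BMM,CMX}. Suppose $n_l/n\to\rho_l$ and the entries of $\sqrt{n_l}\,x_a^l$ have law $\pi_l$. Let $X$ denote all the factors. Let $\xi$ denote side information consisting of the vectors $\sqrt{\nu n_l}\,x_a^l$ in white Gaussian noise. For $x\sim\pi_l$, an independent $z\sim N(0,1)$, and $q\in[0,1]^p$, define
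\[
R_l(q_l)=\sup_{\gamma\ge0}\Big\{I(x;\sqrt\gamma x+z)-\frac\gamma2(1-q_l)\Big\},\qquad R(q)=\sum_l\rho_lR_l(q_l),\qquad Q=\prod_lq_l .
\]
When $r=1$, the normalized information $I(X;Y,\xi)/n$ converges to
\begin{equation}\label{rankone}
I_1(\lambda,\nu)=\min_{q\in[0,1]^p}\Big\{\frac\lambda2(1-Q)+R(q)+\frac\nu2\sum_l\rho_l(1-q_l)\Big\}.
\end{equation}
This is a case of the main theorem of Chen, Mourrat, and Xia \cite{CMX}. They assume bounded entries. The general case follows from (\ref{cont}) below, since restricting $\gamma$ to $[0,\lambda/\rho_l]$ does not change the minimum.

\subsection{Generic-rank asymptotic}

A principal reason to use tensors is that they can be decomposed into many more components than their side length. With equal sides, the number of parameters reaches the number of entries at $r\approx n^{p-1}/p$, which is asymptotically the rank of a generic tensor \cite{AOP}. Such algebraic results do not say what can be estimated once noise is added. We therefore study
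\[
n\to\infty,\qquad r/m\to\alpha\in(0,\infty).
\]
Each component is then far below the threshold of \cite{F}, while the total energy of the signal is $\alpha\lambda$ times that of the noise.

The closest rigorous results reduce fixed-rank tensors \cite{CMX,MoR} and matrices of slowly growing rank \cite{BKR} to finite-dimensional formulas. The matrix analog of our regime is $p=2$ with $r\asymp n$. A replica formula was proposed for it in \cite{SK,KKM}, but that formula neglects correlations and is not exact in general \cite{MKMZ,PBM,BCKO}. For $p\ge3$ we know of no earlier rigorous formula at $r\asymp n^{p-1}$, even for Gaussian factors.

We prove that for every $p\ge3$ the tensor counterpart of the formula of \cite{SK,KKM} is exact. Equivalently, the model obeys Tanaka's formula for multiuser channels \cite{Tan}, with (\ref{rankone}) as the single-user channel. The proofs of Tanaka's formula in \cite{RP,BMDK} use a known design matrix with independent Gaussian entries. Here the design is unknown and highly structured, and its estimate depends on the data.

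Our results concern statistical limits. For $p=3$, known polynomial-time decomposition methods reach $r\approx n^{3/2}$ \cite{MSS}, and there is evidence that this exponent is optimal \cite{W}.

\subsection{Assumptions and notation}

\begin{itemize}
\item[] (A1.\ Noise) All noise variables are independent standard Gaussians, independent of $X$.
\item[] (A2.\ Factors) The entries of the vectors $\sqrt{n_l}\,x_a^l$ are independent. Those of mode $l$ have a fixed law $\pi_l$ with mean zero, variance one, and finite fourth moment.
\item[] (A3.\ Dimensions) The order $p\ge3$ is fixed, $n_l/n\to\rho_l\in(0,\infty)$, and $r/m\to\alpha\in(0,\infty)$.
\end{itemize}
Put $k=p-1\ge2$, so that $r\asymp m\asymp n^k$. We write $|\cdot|$ for the Euclidean norm of a vector, matrix, or tensor, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_j$ for Schatten norms. We set $\mmse(S\mid\cG)=\E|S-\E[S\mid\cG]|^2$. Constants in $\lesssim$ do not depend on $n$. The relation $A\prec a_n$ means $\|A\|_{L^M}\lesssim n^\varepsilon a_n$ for all $M<\infty$ and $\varepsilon>0$. The Ornstein--Uhlenbeck semigroup is $P_\tau$.

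\subsection{Results}

Define
\[
\Phi_\lambda(q)=\frac1{2\alpha}\log\big(1+\alpha\lambda(1-Q)\big)+R(q),\qquad q\in[0,1]^p .
\]

\begin{theorem}\label{main}
Assume A1--A3. For every $\lambda>0$ and $\n\ge0$,
\begin{align}
\lim_{n\to\infty}\frac{I(X;Y,\xi)}{nr}&=\min_{0<\eta\le1}\Big\{I_1(\lambda\eta,\nu)+\frac{\eta-1-\log\eta}{2\alpha}\Big\}\label{dec}\\
&=\min_{q\in[0,1]^p}\Big\{\Phi_\lambda(q)+\frac\nu2\sum_l\rho_l(1-q_l)\Big\}.\label{explicit}
\end{align}
For all but countably many $\lambda$, the minimizers of $\Phi_\lambda$ share one value of $Q$. Whenever they do,
\begin{equation}\label{risk}
\frac1r\mmse(T\mid Y)\longrightarrow\frac{1-Q}{1+\alpha\lambda(1-Q)} .
\end{equation}
\end{theorem}

The data $Y$ do not distinguish the labels $a$. As usual, we break this symmetry with vanishing side information and measure recovery of the factors by
\[
\mathcal O(\lambda)=\lim_{\nu\downarrow0}\limsup_{n\to\infty}\sum_l\rho_l\,\E\big|\E[x_1^l\mid Y,\xi]\big|^2 .
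\]
The critical signal-to-noise ratio is
\begin{equation}\label{crit}
\lambda_c=\frac{K}{\alpha(1-K)}\in(0,\infty],\qquad K=\inf_{q:\,Q>0}\frac{1-e^{-2\alpha R(q)}}{Q}.
\end{equation}

\begin{theorem}\label{phase}
Assume A1--A3. Then $\mathcal O(\lambda)$ is the largest value of $\sum_l\rho_lq_l$ among the minimizers of $\Phi_\lambda$, and it is unchanged if $\limsup$ is replaced by $\liminf$. Moreover:
\begin{enumerate}
\item[(i)] If $\lambda<\lambda_c$, then $\mathcal O(\lambda)=0$. The limit in (\ref{risk}) is $1/(1+\alpha\lambda)$, and a scalar multiple of $Y$ attains it.
\item[(ii)] There is $Q_0>0$ such that for all $\lambda>\lambda_c$, every minimizer has $Q\ge Q_0$. Thus the risk and $\mathcal O$ both jump at $\lambda_c$, when it is finite.
\item[(iii)] For Gaussian factors with all $\rho_l=1$, we have $\lambda_c<\infty$ if and only if $\alpha<1/p$. In that case $\mathcal O(\lambda)$ tends to its maximal value $p$ as $\lambda\to\infty$.
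\item[(iv)] If every $\pi_l$ has finite support, then $\lambda_c<\infty$ for all $\alpha$.
\end{enumerate}
\end{theorem}

\section{Preliminaries}

\subsection{Overview}

We enlarge the model. For $\vartheta=(\lambda,\mu,\nu)\in[0,\infty)^3$, let $D$ consist of $Y$, $\xi$, and a separate observation $\sqrt{\mu n}\,T_a+Z_a$ of each component. Put $F_n(\vartheta)=I(X;D)/(nr)$. The components decouple at $\lambda=0$, so $F_n(0,\mu,\nu)\to I_1(\mu,\nu)$. We use the standard derivative formulas for Gaussian channels.

\begin{lemma}[\cite{PV,PP,RPD}]\label{der}
Let $z$ be standard Gaussian and independent of the signals below. Let $J\succeq0$, and let $C$ be the covariance of a random vector $w$ given $J^{1/2}w+z$. As a function of $J$, the information $I(w;J^{1/2}w+z)$ is concave, with gradient $\frac12\E C$ and Hessian $(B,B')\mapsto-\frac12\E\tr(CBCB')$. Write $\mathcal I(S)=I(S;S+z)$. If $S_\tau=S+\tau S'$, then
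\begin{equation}\label{path}
\frac d{d\tau}\mathcal I(S_\tau)=\E\big\langle S',\,S_\tau-\E[S_\tau\mid S_\tau+z]\big\rangle .
\end{equation}
In particular, for any coupling of $S$ and $S^*$,
\begin{equation}\label{cont}
|\mathcal I(S)-\mathcal I(S^*)|\le(\|S\|_{L^2}+\|S^*\|_{L^2})\,\|S-S^*\|_{L^2}.
\end{equation}
\end{lemma}

Thus the $F_n$ are concave and uniformly Lipschitz, with
\[
2\partial_\lambda F_n=\tfrac1r\mmse(T\mid D),\quad2\partial_\mu F_n=\mmse(T_1\mid D),\quad2\partial_\nu F_n=\sum_l\tfrac{n_l}n\mmse(x_1^l\mid D).
\]
We work along a subsequence on which $F_n\to F$ locally uniformly. Call $\vartheta\in(0,\infty)^3$ \emph{regular} if $F$ is differentiable there. Almost every point is regular. At a regular point, concavity gives $\nabla F_n(\vartheta')\to\nabla F(\vartheta)$ as $n\to\infty$ and then $\vartheta'\to\vartheta$.

The main work is Theorem \ref{key}, which expresses $\partial_\lambda F$ in terms of $\partial_\mu F$. Section \ref{sec3} integrates this equation, following the Hamilton--Jacobi approach of \cite{Mou,CMX}. To obtain the equation we delete one row of the unfolding. Given the remaining data, that row follows a linear model with uncertain design $V=[v_1,\dots,v_r]$. We show that the unknown part of $V$ acts as white noise, and that the known part acts like a Gaussian design. Both steps use $k\ge2$.

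The \emph{reduced model} is obtained by deleting the first coordinate of mode $1$ from all observations. The deleted signal has mean squared norm $O(r)$. Hence $F_n$ changes by $O(1/n)$ and has the same limit $F$.

\subsection{Preliminary lemmas}

By (\ref{cont}), the normalized informations in (\ref{dec}) are continuous in the $\pi_l$ for the Wasserstein distance $W_2$, uniformly in $n$. In proving (\ref{dec}) we may therefore assume that $\pi_l$ is the law of $\varphi_l(g)$, where $g\sim N(0,1)$ and $\varphi_l$ is bounded together with all its derivatives. We assume this everywhere except in Section \ref{sec4}. The factors then have bounded norms. The entire model is a function of one standard Gaussian vector $\omega$, which lists the variables $g$ and the noise.

For $x=\varphi_l(g)$ and smooth $h$, Gaussian integration by parts gives
\begin{equation}\label{stein}
\E\,x\,h(g)=\E\chi(g)h'(g),\qquad\E\,x\,h(x)=\E h'(x)+\E\kappa(x)h''(x).
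\end{equation}
Here $\chi=\int_0^\infty e^{-\tau}P_\tau\varphi_l'\,d\tau$ is bounded and Lipschitz. The second identity, with a bounded $\kappa$, follows by applying the first one again to the centered function $\chi\varphi_l'-1$. Also, for vector-valued $h$, Bessel's inequality for Hermite polynomials gives
\begin{equation}\label{herm}
\big|\nabla_y^j\,\E h(y+\varepsilon g)\big|^2\le j!\,\varepsilon^{-2j}\,\E|h(y+\varepsilon g)|^2 .
\end{equation}

Write $\hat x_a^l=\E[x_a^l\mid D]$. Lemmas \ref{stab} and \ref{surr} hold for both the full and the reduced model. The first is a form of the pinning principle \cite{Mon}.

\begin{lemma}\label{stab}
Let $\vartheta$ be regular and let $\cG\supset\sigma(D)$ satisfy $I(X;\cG\mid D)=o(nr)$. For a fixed set of modes, put $d_a=\bigotimes_lx_a^l-\bigotimes_l\hat x_a^l$. If the $b_a$ are $\cG$-measurable and $\sum_a\E|b_a|^2\lesssim r$, then
\[
\sum_a\E|\ip{d_a}{b_a}|=o(r).\qquad\text{In particular,}\qquad\sum_a\E\big|\E[d_a\mid\cG]\big|^2=o(r).
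\]
\end{lemma}

\begin{proof}
Let $\xi'$ be fresh side information of strength $h$. Then
\[
nr\big(F_n(\lambda,\mu,\nu+h)-F_n(\vartheta)\big)=I(X;\xi'\mid D)\le I(X;\cG\mid D)+\frac h2\sum_{l,a}n_l\mmse(x_a^l\mid\cG).
\]
Divide by $hnr$, let $n\to\infty$, and then let $h\to0$. By regularity, passing from $D$ to $\cG$ lowers $\sum_a\mmse(x_a^l\mid\cdot)$ by $o(r)$. This is the second claim for one mode. Adjoining the signs of $\ip{d_a}{b_a}$ to $\cG$ costs $r$ bits, and gives the first claim for one mode.

For several modes, telescope. Each term of $\ip{d_a}{b_a}$ is at most a constant times $|B_a^\top(x_a^l-\hat x_a^l)|$, where $B_a$ is the mode-$l$ unfolding of $b_a$. This norm is a constant multiple of $\E_g|\ip{x_a^l-\hat x_a^l}{B_ag}|$ for an independent Gaussian $g$, so the one-mode case applies. Finally, take $b_a=\E[d_a\mid\cG]$.
\end{proof}

The hypothesis on $\cG$ is preserved if we adjoin a conditionally independent copy $\omega'$ of $\omega$, and then one index in $\{1,\dots,r\}$ for each $a$. Hence, for bounded vectors $b_1',\dots,b_r'$ determined by $\cG$ and $\omega'$,
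\begin{equation}\label{max}
\sum_a\E\max_j|\ip{d_a}{b_j'}|=o(r).
\end{equation}

Next we show that a posterior mean is close to a Lipschitz function wherever the risk is continuous.

\begin{lemma}\label{lip}
Let $S$ be a bounded random vector, $\hat S_a=\E[S\mid aS+z]$, and $0<\varepsilon<1$. There is an $\varepsilon^{-1}$-Lipschitz map $\Lambda$ with
\[
\E|\Lambda(S+z)-\hat S_1|^2\le2\big(\E|\hat S_1|^2-(1-\varepsilon)\E|\hat S_{1-\varepsilon}|^2\big).
\]
It commutes with every orthogonal map that preserves the law of $S$.
\end{lemma}

\begin{proof}
Put $y=S+z$. The function $\psi(y)=\log\E_Se^{\ip Sy-|S|^2/2}$ is convex, and $\nabla\psi(y)=\hat S_1$. Let $\Lambda$ be the gradient of its Moreau envelope $\psi_\varepsilon(y)=\min_{y'}\{\psi(y')+|y-y'|^2/2\varepsilon\}$. It is equivariant and $\varepsilon^{-1}$-Lipschitz, and the minimizer is $y-\varepsilon\Lambda(y)$. By convexity,
\begin{equation}\label{mor}
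\psi_\varepsilon(y)\ge\psi(y)-\tfrac\varepsilon2|\hat S_1|^2+\tfrac\varepsilon2|\Lambda(y)-\hat S_1|^2 .
\end{equation}
The laws of $aS+z$ solve the continuity equation with velocity $\hat S_a$, and $\E|\hat S_a|^2$ increases with $a$. By \cite[Theorem 8.3.1]{AGS}, $y$ can be coupled with a copy $y'$ of $(1-\varepsilon)S+z$ so that $\E|y-y'|^2\le\varepsilon^2\E|\hat S_1|^2$.

Let $\mathcal K(a)$ be the relative entropy of $aS+z$ with respect to $z$. Then $\mathcal K(1)=\E\psi(y)$, and $\mathcal K'(a)=a\E|\hat S_a|^2$ by Lemma \ref{der}. Gibbs' inequality gives $\E\psi(y')\le\mathcal K(1-\varepsilon)$. Therefore
\[
\E\psi_\varepsilon(y)\le\E\psi(y)-\varepsilon(1-\varepsilon)\E|\hat S_{1-\varepsilon}|^2+\tfrac\varepsilon2\E|\hat S_1|^2 .
\]
Compare this with (\ref{mor}).
\end{proof}

Permutations of the labels $a$, and of the coordinates within each mode, act on $\omega$. A \emph{field} of mode $l$ is a smooth equivariant function $y=(y_a)_{a\le r}$ of $\omega$, with $y_a\in\R^{n_l}$, $\E y_a=0$, and $\|\nabla y\|\prec n^{-1/2}$. For example, $x^l$ is a field. A \emph{matrix field} is a smooth equivariant family of $n_l\times n_{l'}$ matrices $H_a$ with $\|H_a\|\prec1$ and $\|\nabla H\|\prec1$. In both definitions the Jacobian is that of the whole family, taken with its Euclidean norm. We also allow functions of two independent copies of $\omega$. The Appendix collects the estimates we need for fields.

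\begin{lemma}\label{surr}
Let $\vartheta$ be regular and $0<\delta<1$. There are fields $\tilde x^l$ such that:
\begin{enumerate}
\item[(i)] $\limsup_n\E|\tilde x_a^l-\hat x_a^l|^2\le\delta$.
\item[(ii)] $\sup_{|e|=1}|\partial_e\nabla\tilde x^l|\prec n^{-1/2}$.
\item[(iii)] Let $\omega^\circ=\varrho\omega+\sqrt{1-\varrho^2}\,\omega^*$, where $\omega^*$ is an independent copy of $\omega$. Put $G_{ab}=n\nabla\tilde x_a^l(\omega)\nabla\tilde x_b^{l'}(\omega^\circ)^\top$. Uniformly in $\varrho\in[0,1]$, the family $(G_{aa})$ is a matrix field and $\E\max_{a\ne b}|G_{ab}|^2\lesssim n^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $D=S+z$. Then $\E|S|^2\lesssim nr$ and $|\nabla S|^2\lesssim nr$. Lemma \ref{KR}(ii) with $j=k$ gives $\|\nabla S\|\prec1$. Apply Lemma \ref{lip}, retain the coordinates corresponding to $\xi$, divide by $\sqrt{\nu n_l}$, and center. By regularity, for a small fixed $\varepsilon$ this gives an equivariant function $y$ of $\omega$ with
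\[
\E|y-\hat x|^2\le\delta r/4,\qquad\|\nabla y\|\prec n^{-1/2},\qquad\E|\nabla y|^2\lesssim r
\]
for large $n$.

Fix a large $\tau$, depending only on $p$, and put $\tilde x=y-(I-P_\tau)^Ly$. Expansion in Wiener chaos gives
\[
\E|\tilde x-y|^2\le\sup_{j\ge1}j^{-1}(1-e^{-\tau j})^{2L}\;\E|\nabla y|^2 .
\]
Thus (i) holds for a large fixed $L$. Moreover $\tilde x=P_\tau y^\sharp$, where $y^\sharp$ is a fixed linear combination of the $P_{j\tau}y$, so $\|\nabla y^\sharp\|\prec n^{-1/2}$. Applying (\ref{herm}) to $\partial_ey^\sharp$ proves (ii). It follows that $(G_{aa})$ is a matrix field.

Finally, $G_{ab}=e^{-2\tau}\E[G_{ab}^\sharp\mid\omega,\omega^\circ]$ with $G^\sharp=n\nabla y^{\sharp l}(\omega_1)\nabla y^{\sharp l'}(\omega_2)^\top$. Here $\omega_1,\omega_2$ are obtained from $\omega,\omega^\circ$ by independent Ornstein--Uhlenbeck evolutions of length $\tau$. Since $\|G^\sharp\|\prec1$, we have $|G^\sharp|^2\prec nr$. Exchangeability gives $\E|G_{ab}^\sharp|^2\prec n/r\lesssim1/n$ for $a\ne b$. The squared maximal correlation between $(\omega_1,\omega_2)$ and $(\omega,\omega^\circ)$ is at most $2/(e^{2\tau}-1)$. By Nelson's hypercontractivity \cite{Nel}, $\|G_{ab}\|_{L^M}\le\|G_{ab}^\sharp\|_{L^2}$ for $M=e^{2\tau}/2$. The maximum over $r^2$ pairs costs a factor $r^{2/M}$, which is $O(n^{1/8})$ for large $\tau$.
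\end{proof}

The norm of a field concentrates by the Poincar\'e inequality. Letting $\delta\to0$ in (i), we conclude that at regular points
\begin{equation}\label{conc}
\operatorname{Var}|\hat x_a^l|^2\to0 .
\end{equation}

\section{Proof of information results: (\ref{dec}) and (\ref{explicit})}\label{sec3}

Put $H(\lambda,e)=e/(1+\alpha\lambda e)$, which is concave in $e\ge0$. Theorem \ref{key}, proved in Section \ref{sec5}, states that $2\partial_\lambda F=H(\lambda,2\partial_\mu F)$ at regular points. These points are dense and $F$ is concave. Fix $\nu$ and suppress it. For every $\lambda,\mu\ge0$ there is therefore $e\in[0,1]$ such that
\begin{equation}\label{super}
F(\lambda',\mu')\le F(\lambda,\mu)+\tfrac12(\lambda'-\lambda)H(\lambda,e)+\tfrac12(\mu'-\mu)e\qquad\text{for all }\lambda',\mu'\ge0 .
\end{equation}
Fix $\lambda>0$. Put $h=\lambda/N$, $\lambda_j=jh$, and $\mu_N=0$. For $\eta\in(0,1]$ define $\bar e\ge0$ by $\eta=1/(1+\alpha\lambda\bar e)$. Then
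\begin{equation}\label{ints}
\int_0^\lambda\partial_eH(s,\bar e)\,ds=\lambda\eta,\qquad\int_0^\lambda H(s,\bar e)\,ds-\lambda\eta\bar e=\frac{\eta-1-\log\eta}\alpha .
\end{equation}

{\it Upper bound.} Fix $\eta$ and set $\mu_j=\mu_{j+1}+h\,\partial_eH(\lambda_j,\bar e)$. By (\ref{super}) at $(\lambda_j,\mu_j)$ and concavity of $H$,
\[
F(\lambda_{j+1},\mu_{j+1})-F(\lambda_j,\mu_j)\le\tfrac h2\big(H(\lambda_j,\bar e)-\bar e\,\partial_eH(\lambda_j,\bar e)\big).
\]
Sum over $j$ and let $N\to\infty$. By (\ref{ints}), $F(\lambda,0)\le I_1(\lambda\eta,\nu)+(\eta-1-\log\eta)/2\alpha$.

{\it Lower bound.} Proceed downward from $j=N$. Let $e_j$ be the number in (\ref{super}) at $(\lambda_j,\mu_j)$, and set $\mu_{j-1}=\mu_j+h\,\partial_eH(\lambda_j,e_j)$. For every $\bar e\ge0$,
\begin{align*}
F(\lambda_j,\mu_j)-F(\lambda_{j-1},\mu_{j-1})&\ge\tfrac h2\big(H(\lambda_j,e_j)-e_j\partial_eH(\lambda_j,e_j)\big)\\
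&\ge\tfrac h2H(\lambda_j,\bar e)-\tfrac12(\mu_{j-1}-\mu_j)\bar e .
\end{align*}
We have $\mu_0=\lambda\eta$ for some $\eta\in[(1+\alpha\lambda)^{-2},1]$. Take the corresponding $\bar e$ and sum. This gives $F(\lambda,0)\ge I_1(\lambda\eta,\nu)+(\eta-1-\log\eta)/2\alpha-O(1/N)$.

The two bounds identify every subsequential limit and prove (\ref{dec}). Substituting (\ref{rankone}) and minimizing first over $\eta$, at $\eta=1/(1+\alpha\lambda(1-Q))$, gives (\ref{explicit}). \qed

\section{Proof of estimation results: (\ref{risk}) and Theorem \ref{phase}}\label{sec4}

The function $R$ is lower semicontinuous, and $R(0)=0$. By the envelope theorem, the one-sided derivatives of $2\min\Phi_\lambda$ are the extreme values of $H(\lambda,1-Q)$ over the minimizers. This expression is strictly monotone in $Q$. A concave function is differentiable off a countable set, and the derivatives of concave functions converge wherever their limit is differentiable. This proves (\ref{risk}). The same argument for the right derivative of (\ref{explicit}) at $\nu=0$ gives the formula for $\mathcal O(\lambda)$.

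By Lemma \ref{der}, $I(x;\sqrt\gamma x+z)\ge\gamma/2-\gamma^2\E x^4/4$. Hence $R_l(q_l)\ge q_l^2/(4\E x^4)$, and $R(q)\ge cQ^{2/p}$ for some $c>0$. In particular $0<K\le1$. Also,
\[
\Phi_\lambda(q)-\Phi_\lambda(0)=\frac1{2\alpha}\log\Big(1-\frac{\alpha\lambda}{1+\alpha\lambda}Q\Big)+R(q).
\]
For $\lambda<\lambda_c$ this is positive at every $q\ne0$. The estimator $\alpha\sqrt{\lambda/n}\,Y/(1+\alpha\lambda)$ has limiting normalized risk $1/(1+\alpha\lambda)$. This proves (i).

For $\lambda>\lambda_c$ the difference is negative at every minimizer, so $1-\exp(-2\alpha cQ^{2/p})<Q$ there. Since $2/p<1$, this bounds $Q$ away from zero and proves (ii).

For Gaussian factors, $2R_l(q_l)=-\log(1-q_l)-q_l$, which is convex in $\log q_l$. With $\rho_l=1$, the infimum in (\ref{crit}) may thus be restricted to $q=(z,\dots,z)$. So $K<1$ exactly when
\[
\big((1-z)e^z\big)^{\alpha p}>1-z^p\qquad\text{for some }z\in(0,1).
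\]
If $\alpha p<1$, this holds near $z=1$. If $\alpha p\ge1$, it never holds, because $(1-z)e^z\le1-z^3\le1-z^p$. Now let $\lambda\to\infty$. The choice $z=1-1/\lambda$ gives $\Phi_\lambda\le\frac p2\log\lambda+O(1)$, whereas $\Phi_\lambda\ge\frac1{2\alpha}\log\lambda-O(1)$ on $\{Q\le1-\varepsilon\}$. For $\alpha p<1$ the minimizers therefore have $Q\to1$. This proves (iii).

For finitely supported $\pi_l$, the value $R_l(1)$ is the entropy of $\pi_l$, which is finite. Taking $q=(1,\dots,1)$ in (\ref{crit}) proves (iv). \qed

\section{Risk of the sum and risk of a summand}\label{sec5}

\begin{theorem}\label{key}
At every regular $\vartheta$,
\[
2\partial_\lambda F=\frac e{1+\alpha\lambda e},\qquad\text{where }e=2\partial_\mu F .
\]
\end{theorem}

The same relation holds in linear regression with independent Gaussian design \cite{BMDK}.

Pass to a subsequence on which $q_l=\lim\E|\hat x_a^l|^2$ exists in the full model, and put
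\[
\bar q=q_2\cdots q_p,\qquad\sigma^2=\alpha(1-\bar q).
\]
By Lemma \ref{stab} and (\ref{conc}), $e=1-q_1\bar q$.

From now on $X$, $D$, $\omega$, and $\hat x$ refer to the reduced model. Let $w\in\R^r$ list the deleted entries of the vectors $\sqrt n\,u_a$. It is independent of $\omega$. Put $\hat V=\E[V\mid D]$ and $\zeta=V-\hat V$, with columns $\hat v_a$ and $\zeta_a$. The deleted data carry $O(r)$ information, so by Lemma \ref{stab} the limits $q_2,\dots,q_p$ are the same in both models. The same lemma and (\ref{conc}) give, in $L^2$,
\begin{equation}\label{vhat}
\hat v_a-\textstyle\bigotimes_{l\ge2}\hat x_a^l\to0,\qquad|\hat v_a|^2\to\bar q,\qquad|\zeta_a|^2\to1-\bar q .
\end{equation}
In particular, Lemma \ref{stab} and (\ref{max}) hold with $\zeta_a$ in place of $d_a$. The $v_a$ are independent and bounded, with $\E v_av_a^\top=I/m$. Expanding $\tr(VV^\top)^3$ and using Jensen's inequality, we get
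\begin{equation}\label{six}
\E\|V\|_6^6+\E\|\hat V\|_6^6+\E\|\zeta\|_6^6\lesssim r .
\end{equation}

The first lemma says that the unknown part of the design is isotropic.

\begin{lemma}\label{white}
Fix $\varepsilon>0$ and let $\cG=\sigma(D,w,Vw+\varepsilon g)$, where $g$ is an independent standard Gaussian vector. Then $\E\big|\E[\zeta\zeta^\top\mid\cG]-\sigma^2I\big|^2=o(r)$.
\end{lemma}

\begin{proof}
{\it Step 1: smooth test matrices.} By (\ref{six}) and the inequality $|A|^4\le\|A\|_1\|A\|_3^3$, it suffices to show that the expected trace norm is $o(r)$. The trace itself is controlled by (\ref{vhat}). Lemma \ref{stab} gives $\E|\E[\zeta\mid\cG]|^2=o(r)$. It remains to prove
\begin{equation}\label{goal}
\E\ip{\Psi_0}{VV^\top-\hat V\hat V^\top}=o(r)
\end{equation}
for traceless $\cG$-measurable matrices $\Psi_0$ with $\|\Psi_0\|\le1$.

Choose a regular $\vartheta^+$ that strictly exceeds $\vartheta$ in each coordinate, with reduced data $D^+$. Let $\cD=(D^+,w,2\varepsilon^{-1}Vw+g^+)$, where $g^+$ is fresh noise. We may generate the variables defining $\cG$ from $\cD$ by keeping $w$, rescaling the other coordinates, and adding nondegenerate Gaussian noise to them. By (\ref{herm}), $\Psi=\E[\Psi_0\mid\cD]$ is a smooth function of those coordinates, with
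\[
\tr\Psi=0,\qquad\|\Psi\|\le1,\qquad|\nabla\Psi|^2\lesssim m .
\]
In (\ref{goal}), replace $\hat v_a$ by $\bigotimes_{l\ge2}\E[x_a^l\mid D^+]$. By (\ref{vhat}) and regularity of $\vartheta$, the error divided by $r$ vanishes as $n\to\infty$ and then $\vartheta^+\to\vartheta$. After this replacement, $\Psi_0$ may be replaced by $\Psi$. For the rest of the proof $\vartheta^+$ is fixed, and $\omega$, $\hat x$, and $\tilde x$ refer to $D^+$.

{\it Step 2: integration by parts.} View an $m\times m$ matrix as a tensor with $2k$ slots, the last of mode $p$. The difference to be tested is a sum of $2k$ telescoping terms. The $j$-th term has $\hat x$ in the slots before $j$, $x-\hat x$ in slot $j$, and $x$ in the slots after $j$. The last term contributes $o(r)$ by Lemma \ref{stab}.

In each other term, replace $\hat x$ by the fields $\tilde x$ of Lemma \ref{surr}. Since $\|\Psi\|\le1$, this costs $O(\sqrt\delta\,r)+o(r)$, with an implied constant independent of $\delta$. Let $y_a$ be the tensor product of the fields in the first $2k-1$ slots. One of these fields is $\tilde d=x^l-\tilde x^l$. Let $g_{ia}$ be the Gaussian variable underlying the $i$-th entry of $x_a^p$, and write $\partial_{ia}=\partial/\partial g_{ia}$. By (\ref{stein}),
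\begin{equation}\label{ibp}
\sum_a\E\ip\Psi{y_a\otimes x_a^p}=\frac1{\sqrt{n_p}}\sum_{a,i}\E\,\chi(g_{ia})\Big(\ip\Psi{\partial_{ia}y_a\otimes e_i}+\ip{\partial_{ia}\Psi}{y_a\otimes e_i}\Big).
\end{equation}
For each factor $z$ of $y$, the matrices with columns $n\,n_p^{-1/2}\chi(g_{ia})\partial_{ia}z_a$ form a matrix field, by Lemma \ref{surr}(ii). Lemma \ref{self} and $\tr\Psi=0$ therefore show that the first part of (\ref{ibp}) is $o(r)$.

{\it Step 3: two conditional copies.} Let $S$ be the signal in the noisy coordinates of $\cD$. The second part of (\ref{ibp}) equals $\E\ip{\nabla\Psi}\Xi$, where
\[
\Xi=n_p^{-1/2}\sum_{a,i}\chi(g_{ia})\,\partial_{ia}S\otimes y_a\otimes e_i .
\]
Let a prime denote a conditionally independent copy given $\cD$. Since $\nabla\Psi$ is $\cD$-measurable,
\begin{equation}\label{cs}
\big(\E\ip{\nabla\Psi}\Xi\big)^2\lesssim m\,\E\ip\Xi{\Xi'}=m\sum_{a,b}\E\,\Gamma_{ab}\ip{y_a}{y_b'},
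\end{equation}
where $\Gamma_{ab}=n_p^{-1}\sum_i\chi(g_{ia})\chi(g_{ib}')\ip{\partial_{ia}S}{\partial_{ib}S'}$. Put $\mathsf c_a=\bigotimes_{l<p}x_a^l$ and $\mathsf b_a=\bigotimes_{1<l<p}x_a^l$. The explicit form of $S$ gives
\[
|\Gamma_{ab}|\lesssim|\ip{\mathsf c_a}{\mathsf c_b'}|+\mathbf 1_{a=b}+n^{-1}|\ip{\mathsf b_a}{\mathsf b_b'}| .
\]
For any family of vectors $z_a$, Cauchy--Schwarz applied to $\sum_az_az_a^\top$ gives
\begin{equation}\label{copy}
\sum_{a,b}\E\ip{z_a}{z_b'}^2\le\sum_{a,b}\E\ip{z_a}{z_b}^2 .
\end{equation}
Hence $\E|\Gamma|^2\lesssim r+r^2n^{-k}\lesssim r$. We claim that, with $C$ independent of $\delta$,
\begin{equation}\label{claim}
\sum_{a,b}\E\ip{y_a}{y_b'}^2\le C\delta r+o(r).
\end{equation}
Given this, (\ref{cs}) bounds (\ref{ibp}) by $O(\delta^{1/4}r)+o(r)$. Letting $\delta\to0$ and then $\vartheta^+\to\vartheta$ proves (\ref{goal}).

{\it Step 4: proof of (\ref{claim}).} Choose a factor $z$ of $y$ other than $\tilde d$. Call a pair $(a,b)$ small if $|\ip{z_a}{z_b'}|\le n^{-1/10}$, and large otherwise. Apply (\ref{copy}) and Lemma \ref{KR}(i) to the product of the other $2k-2$ factors. The small pairs contribute
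\[
\prec n^{-1/5}\big(r+r^2n^{-(2k-2)}\big)\lesssim n^{-1/5}r,
\]
where the last step uses $k\ge2$.

For the large pairs, we discard an event whose probability is smaller than any power of $n$. All vectors in the fields then have norm at most $4$, and $|\ip{z_b'}{z_{b'}'}|\le n^{-2/5}$ for $b\ne b'$. Any set of at most $n^{2/5}$ of the $z_b'$ has a Gram matrix of norm at most $17$, so $\sum_b\ip{z_a}{z_b'}^2\le272$ over such a set. It follows that each $a$ lies in $O(n^{1/5})$ large pairs, and that the same bound holds for the sum over all of them. The large pairs thus contribute at most
\[
C\sum_a\max_b\ip{\tilde d_a}{\tilde d_b'}^2\le C'\sum_a\Big(\max_b|\ip{x_a^l-\hat x_a^l}{\tilde d_b'}|+|\hat x_a^l-\tilde x_a^l|^2\Big).
\]
Now use (\ref{max}) and Lemma \ref{surr}(i).
\end{proof}

\begin{lemma}\label{gauss}
Given $D$, the pair $(\zeta w,w)$ can be coupled with a pair $(\sigma g,w^*)$ of law $N(0,\sigma^2I_m)\otimes\pi_1^{\otimes r}$ so that the mean squared distance, averaged over $D$, is $o(r)$.
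\end{lemma}

\begin{proof}
Both pairs have fourth moments $O(r^2)$, so it suffices to bound the expected $W_1$ distance by $o(\sqrt r)$. Take a $D$-measurable $1$-Lipschitz function on $\R^{m+r}$, and let $h$ be its convolution with $N(0,\varepsilon^2I)$. By (\ref{herm}), $|\nabla^2h|+|\nabla^3h|\lesssim1$ for fixed $\varepsilon$. With fresh Gaussian vectors $g$ and $g'$, put
\[
y_\tau=\big(\sqrt\tau\,\zeta w+\sqrt{1-\tau}\,\sigma g,\ w\big)+\varepsilon g' .
\]
The two smoothings cost $O(\varepsilon\sqrt r)$. It is therefore enough to show that $\E h(y_1)-\E h(y_0)=o(\sqrt r)$.

Regard $\zeta_a\in\R^m$ and $e_a\in\R^r$ as vectors in $\R^{m+r}$. By (\ref{stein}),
\begin{align*}
2\frac d{d\tau}\E h(y_\tau)={}&\E\ip{\nabla^2h}{\zeta\zeta^\top-\sigma^2I_m}+\frac1{\sqrt\tau}\sum_a\E\nabla^2h[\zeta_a,e_a]\\
&+\frac1{\sqrt\tau}\sum_a\E\,\kappa(w_a)\nabla^3h[\zeta_a,\sqrt\tau\zeta_a+e_a,\sqrt\tau\zeta_a+e_a].
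\end{align*}
We can realize $y_\tau$ as a function of independent noise and the $\sigma$-field $\cG$ of Lemma \ref{white}. So each tensor paired with a derivative of $h$ may be replaced by its conditional mean given $\cG$. The first term is then $o(\sqrt r)$ by Lemma \ref{white}.

Let $\zeta'$ be a conditionally independent copy given $\cG$, and put $M_a=\max_b|\ip{\zeta_a}{\zeta_b'}|\lesssim1$. The remaining conditional means have mean squared norm at most a constant times
\[
\sum_a\E|\ip{\zeta_a}{\zeta_a'}|+\sum_{a,b}\E|\ip{\zeta_a}{\zeta_b'}|^3\le\sum_a\E M_a+\Big(\sum_a\E M_a^3\Big)^{1/3}\big(\E\|\zeta^\top\zeta'\|_3^3\big)^{2/3}.
\]
This is $o(r)$ by (\ref{max}) and (\ref{six}). The bounds are uniform in $\tau$ apart from the integrable factor $\tau^{-1/2}$.
\end{proof}

We turn to the known part of the design. Let $\tilde V$ have columns $\tilde v_a=\bigotimes_{l\ge2}\tilde x_a^l$, where $\tilde x$ is given by Lemma \ref{surr} at $\vartheta$. Put $\tilde q=\E|\tilde v_a|^2$. By (\ref{vhat}), for large $n$,
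\begin{equation}\label{vtilde}
\E|\tilde V-\hat V|^2=O(\delta r),\qquad\tilde q=\bar q+O(\sqrt\delta).
\end{equation}

\begin{lemma}\label{linear}
Let $f(s,t)=r^{-1}I(w;\sqrt s\,\tilde Vw+z,\sqrt t\,w+z'\mid\omega)$. Then
\[
\partial_sf-\tilde q\,(1-2\alpha s\,\partial_sf)\,\partial_tf\longrightarrow0
\]
in $L^1$ on every compact rectangle in $(0,\infty)^2$.
\end{lemma}

\begin{proof}
Let $C$ be the posterior covariance of $w$, and put $A=\tilde VC$ and $L=I-s\tilde VC\tilde V^\top$. Write $\E_\omega$ for expectation given $\omega$, and $f_\omega$ for the normalized information at a fixed $\omega$. By Lemma \ref{der},
\[
2r\,\partial_sf_\omega=\E_\omega\ip{\tilde V}A,\qquad2r\,\partial_tf_\omega=\E_\omega\tr C .
\]
The three second derivatives of $-2rf_\omega$ are $\E_\omega|\tilde VC\tilde V^\top|^2$, $\E_\omega|A|^2$, and $\E_\omega|C|^2$. Integrating them over the rectangle gives, for every $\omega$,
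\begin{equation}\label{pin}
\iint\E_\omega\big(|C|^2+|A|^2+|L|^2\big)\,ds\,dt\lesssim r+|\tilde V|^2 .
\end{equation}
All errors below are understood in $L^1(ds\,dt)$.

{\it Step 1: integration by parts.} The derivative of $rf_\omega$ with respect to the matrix $\tilde V$ is $s\E_\omega A$. By Lemma \ref{der}, its second derivative in directions $B,B'$ is
\[
s\,\E_\omega\big[\tr(B^\top LB'C)-s\tr(B^\top AB'^\top A)\big].
\]
We use the Gaussian covariance identity $\operatorname{Cov}(h_1,h_2)=\int_0^1\E\ip{\nabla h_1(\omega)}{\nabla h_2(\omega^\circ)}\,d\varrho$. Since $|\E\tilde V|\prec1$ by Lemma \ref{KR}(ii), it gives
\begin{equation}\label{cov}
\E\ip{\tilde V}A=\int_0^1\sum_{a,b}\E\big[C_{ab}\ip L{\cT_{ab}}-sA_b^\top\cT_{ab}A_a\big]\,d\varrho+o(r).
\end{equation}
Here $A_a$ is a column of $A$, and $\cT_{ab}=\nabla\tilde v_a(\omega)\nabla\tilde v_b(\omega^\circ)^\top$.

Up to the order of the slots, $\cT_{ab}$ is a sum over modes $l,l'\ge2$ of terms $n^{-1}G_{ab}\otimes\mathsf b_a\mathsf b_b^{\circ\top}$. The vector $\mathsf b_a$ is $\tilde v_a(\omega)$ with mode $l$ omitted, and $\mathsf b_b^\circ$ is $\tilde v_b(\omega^\circ)$ with mode $l'$ omitted. By Lemma \ref{KR}(ii), the matrices $\mathsf B,\mathsf B^\circ$ with these columns satisfy $\|\mathsf B\|\,\|\mathsf B^\circ\|\prec n$.

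{\it Step 2: the terms with $a\ne b$.} Put $\epsilon_n=n^{-1}\|\mathsf B\|\,\|\mathsf B^\circ\|\max_{a\ne b}|G_{ab}|$. Then
\[
\Big|\frac1n\sum_{a\ne b}C_{ab}\,G_{ab}\otimes\mathsf b_a\mathsf b_b^{\circ\top}\Big|\le\epsilon_n|C| .
\]
Let $A_b[\mathsf b_a]\in\R^{n_l}$ denote the contraction of $A_b$ with $\mathsf b_a$. We have $\sum_{a,b}|A_b[\mathsf b_a]|^2\le\|\mathsf B\|^2|A|^2$, and hence
\[
\frac1n\sum_{a\ne b}\big|A_b[\mathsf b_a]^\top G_{ab}\,A_a[\mathsf b_b^\circ]\big|\le\epsilon_n|A|^2 .
\]
By (\ref{pin}) and Lemma \ref{surr}(iii), both contributions to (\ref{cov}) are $o(r)$.

{\it Step 3: the terms with $a=b$.} Since $\max_a\|\cT_{aa}\|\prec1/n$, the terms $A_a^\top\cT_{aa}A_a$ contribute $o(r)$. By Lemma \ref{self} and (\ref{pin}), the remaining terms equal $\tau_\varrho\E[\tr L\,\tr C]+o(r)$ for a nonrandom $\tau_\varrho$. Taking traces in Lemma \ref{self} gives $m\tau_\varrho=\E\tr\cT_{aa}+o(1)$. The integral of this over $\varrho$ is $\tilde q+o(1)$, by the covariance identity. Therefore
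\begin{equation}\label{almost}
\E\ip{\tilde V}A=\frac{\tilde q}m\,\E[\tr L\,\tr C]+o(r).
\end{equation}

{\it Step 4: concentration of $\tr C$.} Given $\omega$, apply Lemma \ref{lip} to the signal $(\sqrt s\tilde Vw,\sqrt t\,w)$. The integral of its error bound over the rectangle is $O(\varepsilon(r+|\tilde V|^2))$, since a dilation by $(1-\varepsilon)^2$ changes the rectangle by a set of area $O(\varepsilon)$. Let $\hat w$ be the posterior mean. Up to a mean squared error $O(\varepsilon r)$, the norm $|w-\hat w|$ is thus a Lipschitz function of the Gaussian variables underlying $w,z,z'$. The Lipschitz constant is $O((1+\|\tilde V\|)/\varepsilon)\prec1$. The Poincar\'e inequality, followed by $\varepsilon\to0$, shows that $\tr C-\E_\omega\tr C=o(r)$.

Next, $\|\nabla\tilde V\|\prec n^{-1/2}$ and $|\E_\omega A|\le|\tilde V|$, so $\operatorname{Var}f_\omega\to0$ by the Poincar\'e inequality. As $f_\omega$ is concave in $t$ with bounded slope, $\partial_tf_\omega-\partial_tf\to0$ in $L^1$. Hence the bounded variable $\tr C/r$ concentrates around its mean, and the expectation in (\ref{almost}) factors. Substituting $\E\tr L=m-2sr\,\partial_sf$ completes the proof.
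\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
The deleted observations are Gaussian observations of
\[
S=\big(\sqrt s\,Vw,\ \sqrt t\,w,\ (\sqrt\mu\,w_av_a)_{a\le r}\big)
\]
at $(s,t)=(\lambda,\nu)$. Let $\Delta_n(s,t)=I(S;S+z\mid D)/r$. Pass to a subsequence on which these concave functions converge to a limit $\Delta$.

The derivatives $2r\partial_s\Delta_n$ and $2r\partial_t\Delta_n$ are the risks for $Vw$ and for $w$. When $(s,t)$ is within $h$ of $(\lambda,\nu)$, they lie between the corresponding risks in the full model at $(\lambda\pm h,\mu,\nu\pm h)$. The rows are exchangeable, the risk of each mode is monotone, and $\vartheta$ is regular. Consequently
\begin{equation}\label{rowlim}
2\nabla\Delta(s,t)\longrightarrow\big(2\partial_\lambda F(\vartheta),\,1-q_1\big)\qquad\text{as }(s,t)\to(\lambda,\nu)
\end{equation}
through points of differentiability.

We simplify $S$ in three steps. First, replace $v_a$ by $\hat v_a+\tau\zeta_a$ in the last block. By (\ref{path}), Lemma \ref{stab}, and (\ref{vhat}), the derivative of the normalized information in $\tau$ is $\mu\tau(1-\bar q)+o(1)$. Passing to $\tau=0$ therefore changes $\Delta$ by a constant. At $\tau=0$, the last block is a scalar channel for each $w_a$, of strength $\mu|\hat v_a|^2$. By (\ref{cont}) and (\ref{vhat}), it can be absorbed by increasing $t$ to $t+\mu\bar q$.

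Second, replace $(Vw,w)$ by $(\hat Vw^*+\sigma g,w^*)$, using Lemma \ref{gauss}. To see that $\E|\hat V(w-w^*)|^2=o(r)$, split the singular values of $\hat V$ at a level $M$. The lower part contributes $o(r)$. The upper part contributes $O(r/M^4)$ by (\ref{six}), because each of $w,w^*$ is isotropic given $D$.

Third, replace $\hat V$ by $\tilde V$, using (\ref{vtilde}). By (\ref{cont}) and the chain rule, we arrive at
\[
\Delta_n(s,t)=\frac{\mu(1-\bar q)}2+\frac1{2\alpha}\log(1+s\sigma^2)+f\Big(\frac s{1+s\sigma^2},\,t+\mu\bar q\Big)+O(\sqrt\delta)+o(1).
\]
Let $n\to\infty$ and then $\delta\to0$. Gradients of convergent concave functions converge almost everywhere. By Lemma \ref{linear}, the limit of $f$ satisfies $\partial_sf=\bar q\,\partial_tf/(1+2\alpha s\bar q\,\partial_tf)$. Differentiating the last display and using $\sigma^2=\alpha(1-\bar q)$ gives
\[
2\partial_s\Delta=\frac{e_*}{1+\alpha s\,e_*},\qquad e_*=1-\bar q+2\bar q\,\partial_t\Delta,
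\]
almost everywhere. Now let $(s,t)\to(\lambda,\nu)$. By (\ref{rowlim}), the left side tends to $2\partial_\lambda F(\vartheta)$, and $e_*\to1-q_1\bar q=e$.
\end{proof}

\appendix
\section{Appendix}

We use two published inequalities. Pisier's inequality \cite{Pis} states that for any norm $\mathsf N$, any smooth vector-valued $h$, and $M\ge1$,
\begin{equation}\label{pisier}
\E\,\mathsf N(h-\E h)^M\le(\pi/2)^M\,\E\,\mathsf N\big(\nabla h(\omega)\,\omega^*\big)^M,
\end{equation}
where $\omega^*$ is an independent copy of $\omega$. The matrix Rosenthal inequality \cite[Theorem A.1]{CGT} states that for independent positive semidefinite $d\times d$ matrices $W_a$ and fixed $M\ge1$,
\begin{equation}\label{ros}
\Big(\E\Big\|\sum_aW_a\Big\|^M\Big)^{1/M}\lesssim\Big\|\sum_a\E W_a\Big\|+\log(2d)\,\big(\E\max_a\|W_a\|^M\big)^{1/M}.
\end{equation}

\begin{lemma}\label{KR}
Let $y,y^1,\dots,y^j$ be fields, and let $W$ have columns $W_a=y_a^1\otimes\cdots\otimes y_a^j$.
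\begin{enumerate}
\item[(i)] $|y_a|\prec1$, and $\ip{y_a}{y_b}\prec n^{-1/2}$ for $a\ne b$. The same bounds hold for $y_a=(H_a-\E H_a)/\sqrt n$ when $H$ is a matrix field.
\item[(ii)] If $j\le k$ and the modes are distinct, then $|\E W_a|\prec n^{-j/2}$ and $\|W\|^2\prec r/n^j$.
\item[(iii)] If $j=2k-2$, then $\|W-\E W\|\prec n^{1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For a field, $|y_a|\prec1$ follows from (\ref{pisier}). For a matrix field it follows from $\|H_a\|\prec1$. The gradient of $\ip{y_a}{y_b}$ is $\prec n^{-1/2}$, and so is its fluctuation. The vector $y_a$ has dimension $O(n^2)$, so the Poincar\'e inequality gives $\E|\sum_ay_a|^2\prec nr$. By exchangeability, $|\E\ip{y_a}{y_b}|\prec n/r\lesssim1/n$.

Let $W^{(i)}$ be $W$ with the $i$-th factor omitted. We claim that
\begin{equation}\label{rec}
\max_i\|W^{(i)}\|\prec a_n\quad\text{implies}\quad\|W-\E W\|\prec1+a_nn^{-1/2}.
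\end{equation}
By (\ref{pisier}), it suffices to bound the matrix with columns $h_a\otimes W_a^{(i)}$, where $h=\nabla y^i\,\omega^*$. Given $\omega$, the vector $h$ is Gaussian with covariance at most $\|\nabla y^i\|^2I$. Adding an independent Gaussian vector can only increase the moments of a norm, so we may assume equality. The columns are then independent, and (\ref{ros}) gives (\ref{rec}).

(ii) By equivariance, $\E W_a$ is a constant tensor. The sum of its entries is $\E\prod_i\ip{\mathbf 1}{y_a^i}$, which is $\prec1$ by (\ref{pisier}). This gives the first bound. The second follows from (\ref{rec}) by induction, starting from $\|W\|^2=r$ at $j=0$.

(iii) By (i) and Gershgorin's theorem, $\|W^{(i)}\|^2\prec1+rn^{-(2k-3)/2}\lesssim n^{3/2}$. Apply (\ref{rec}).
\end{proof}

\begin{lemma}\label{self}
View $m\times m$ matrices as tensors with $2k$ slots, two for each mode $l\ge2$. Let $\cT_a$ be the tensor product of $H_a/n$, placed in two slots, with fields in the other $2k-2$ slots, where $H$ is a matrix field. There is a nonrandom $\tau$ such that
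\[
\sup_{c\in\R^r,\ |c|=1}\Big|\sum_ac_a(\cT_a-\tau I)\Big|\prec n^{-1/4}.
\]
\end{lemma}

\begin{proof}
By equivariance, $\E H_a=\gamma I+\gamma'\mathbf 1\mathbf 1^\top/n$ with $\gamma,\gamma'\prec1$. The term $\gamma I$ is absent unless the two slots have the same mode.

Put $H_a^0=H_a-\gamma I$. Lemma \ref{KR}(i) gives $\ip{H_a^0}{H_b^0}\prec\sqrt n$ for $a\ne b$. The tensors built from $H_a^0$ therefore have a Gram matrix with diagonal entries $\prec1/n$ and off-diagonal entries $\prec n^{-3/2}n^{-(k-1)}$. By Gershgorin's theorem its norm is $\prec n^{-1/2}$, as required.

What remains is $(\gamma I/n)\otimes W_a$, where $|\gamma I/n|\prec n^{-1/2}$ and $W_a=\mathsf b_a\mathsf b_a'^\top$. Each of $\mathsf b_a,\mathsf b_a'$ is a product of fields over the same $k-1$ distinct modes. By Lemma \ref{KR}(iii), we may replace $W_a$ by $\E W_a$.

By Lemma \ref{KR}(ii), $\|\E W_a\|=r^{-1}\|\E\sum_b\mathsf b_b\mathsf b_b'^\top\|\prec n^{1-k}$. By equivariance, $\E W_a$ is a linear combination of tensor products of $I$ and $\mathbf 1\mathbf 1^\top$. It thus acts as a scalar $\tau'$ on the tensor product of the spaces $\mathbf 1^\perp$, which has codimension $O(n^{k-2})$. Hence $|\E W_a-\tau'I|^2\prec n^{2-2k}n^{k-2}=n^{-k}$. Since $|\sum_ac_a|\le\sqrt r$, the claim follows with $\tau=\gamma\tau'/n$.
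\end{proof}

\end{document}
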